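# Minimal paths in Hofer's metric: a sharp criterion without the short-loop hypothesis, and a time-dependent counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lalonde and McDuff gave a capacity criterion for a Hamiltonian path to minimize Hofer length in its homotopy class. To obtain minimality among all paths, they assumed that there are no short loops. We remove this assumption on every closed symplectic manifold. The criterion gives minimality among all paths up to half the uniruling area, and the factor one half is sharp. On manifolds that are not uniruled there is no restriction on the length. We also disprove the conjectured time-dependent version of the criterion "no closed trajectories implies minimality", and we find the length at which it starts to fail.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold of positive dimension. A function $H:[0,1]\times M\to\mathbb R$ generates a path $\phi_H^t$ by $\iota_{X_t}\omega=dH_t$. The length of this path is
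$$L(H)=\int_0^1\operatorname{osc}H_t\,dt,\qquad \operatorname{osc}=\max-\min .$$
The Hofer norm $\|\phi\|$ is the infimum of $L(H)$ over all $H$ with $\phi_H^1=\phi$. We use the following terms.

- The path is *minimal* if $L(H)=\|\phi_H^1\|$. It is *homotopically minimal* if no path homotopic to it with fixed endpoints is shorter.
- $H$ is *quasi-autonomous* if the functions $H_t$ have a common global maximum point and a common global minimum point.
- A *closed trajectory* is a curve $\phi_H^t(x)$, $0\le t\le\tau$, with $0<\tau\le1$ and $\phi_H^\tau(x)=x$.
- An autonomous Hamiltonian is *slow* if it has no nonconstant contractible periodic orbit of period less than $1$.

Give $M\times\mathbb R^2$ the form $\omega+ds\wedge dt$. For an open subset $R$, let $c(R)$ be the supremum of $\max G$ over slow functions $G\ge0$ on $M\times\mathbb R^2$ that have compact support in $R$ and equal their maximum on a nonempty open set. This is the $\pi_1$-sensitive Hofer–Zehnder capacity. It is at least the usual Hofer–Zehnder capacity $c_{HZ}$, and hence at least the Gromov capacity $c_G$. Following [LM], put
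$$R_\nu^-(H)=\{0<t<1,\ \min H_t-\nu<s<H_t(x)\},$$
$$R_\nu^+(H)=\{0<t<1,\ H_t(x)<s<\max H_t+\nu\},$$
and $c^\pm(H)=\inf_{\nu>0}c(R_\nu^\pm(H))$. Each of the hypotheses $c_G(H)\ge L(H)$ and $c_{HZ}(H)\ge L(H)$ of [LM] implies
$$c^-(H)\ge L(H)\quad\text{and}\quad c^+(H)\ge L(H).\tag{$*$}$$

### 1.1 Previous results

**Homotopical minimality.** Lalonde and McDuff [LM, Theorem 1.3] proved that their capacity hypotheses imply homotopical minimality, under restrictions on $M$. For $c_G$ these restrictions were later removed; see [MS, M2]. Slow autonomous Hamiltonians are homotopically minimal on every closed $M$. This is due to McDuff–Slimowitz [MS], with a technical hypothesis removed by Schlenk [Sch]. See also Entov [En] and Oh [O1, O3].

**Minimality among all paths.** Theorem 1.9 of [LM] requires $L(H)\le r_1/2$, where $r_1$ is the infimum of the positive Hofer lengths of classes in $\pi_1\mathrm{Ham}(M)$. Positivity of $r_1$ is the "no short loops" hypothesis.

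McDuff [M2] proved without this hypothesis that sufficiently short pieces of geodesics are minimal. Her argument uses embedded balls and the bound $L(H)<\hbar/4$ (see [M2, §4.4] and [M3, §5]). Here $\hbar$ is the least area of a nonzero class with a nonzero three-point Gromov–Witten invariant. She also proved minimality, with no length bound, for the autonomous flows of [MS] when $\omega$ vanishes on $\pi_2(M)$.

**Time-dependent Hamiltonians.** Lalonde and McDuff suggested that the absence of nonconstant closed trajectories might also suffice for quasi-autonomous $H$ [LM, after Corollary 1.10]. McDuff and Slimowitz considered it "very likely" that their theorem holds on general $M$ in the time-dependent case [MS, §1.1]. Under isolation or nondegeneracy assumptions, this is known:

- for $\mathbb R^{2n}$ (Siburg [Si]);
- for weakly exact or aspherical manifolds (Oh [O1], Kerman–Lalonde [KL]);
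- for weakly monotone $M^{2n}$ with minimal Chern number outside $[1,n]$ (Lalonde [La]).

Kerman [Ke] has related results for short paths.

### 1.2 New results

Define the *uniruling area* using genus-zero Gromov–Witten invariants:
$$u(M)=\inf\{\omega(B):\ B\ne0,\ \mathrm{GW}_B(\xi,\xi',pt)\ne0\text{ for some }\xi,\xi'\in H_*(M;\mathbb Q)\},$$
with $\inf\emptyset=\infty$. Then $u(M)\ge\hbar$, and $\hbar>0$ by Gromov compactness.

**Theorem A.** *On every closed $M$, any two Hamiltonians with $\phi_H^1=\phi_K^1$ satisfy*
$$L(H)+L(K)\ge\min\{c^-(H)+c^+(H),\ u(M)\}.$$
*If the two paths are homotopic, the term $u(M)$ may be omitted. In particular, $(*)$ implies homotopical minimality and*
$$\|\phi_H^1\|\ge\min\{L(H),\ u(M)-L(H)\}.\tag{1}$$
*So a path satisfying $(*)$ is minimal among all paths whenever $L(H)\le u(M)/2$.*

**Corollary B.** *Every slow autonomous $H$ satisfies (1). Thus $\|\phi_H^1\|=\operatorname{osc}H$ whenever $\operatorname{osc}H\le u(M)/2$.*

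The homotopic case is essentially known. The new part is the comparison with arbitrary paths, where the threshold $\hbar/4$ becomes $u(M)/2$ and the Hofer–Zehnder capacity replaces embedded balls.

The gain can be infinite. We have $u(M)=\infty$ if $c_1$ is a nonpositive multiple of $[\omega]$ on $\pi_2(M)$, for dimension reasons. The same holds if $M$ is Kähler and some point lies on no rational curve. For example, a Kähler blow-up of a K3 surface has $u=\infty$, while $\hbar$ is at most the area of the exceptional sphere.

Inequality (1) is sharp. On $\mathbb{CP}^n$ with lines of area $1$ we have $u=1$. For $0\le\lambda\le1$, the Hamiltonian $\lambda|z_0|^2/|z|^2$ is slow and has the same time-one map as $(\lambda-1)|z_0|^2/|z|^2$. So equality holds in (1) for every such $\lambda$, and minimality fails as soon as $\lambda>u/2$.

The second main result disproves the time-dependent conjecture, even when the extrema and all fixed points are nondegenerate. Write $S^2(a)$ for the sphere of area $a$.

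**Theorem C.** *Let $N$ be any closed connected symplectic manifold of positive dimension. For every sufficiently small $a>0$ and every $\eta>0$, there is a Hamiltonian $H$ on $S^2(a)\times N$ with the following properties.*

1. *There are points $P,p$ such that every $H_t$ has its unique global maximum at $P$ and its unique global minimum at $p$. Both are nondegenerate.*
2. *There is a finite set $C$ such that $\operatorname{Fix}\phi_H^t=C$ for every $t\in(0,1]$, and all these fixed points are nondegenerate.*
3. *$a<L(H)<a+\eta$.*
4. *The path is not homotopically minimal.*

By property 2, neither the flow nor its linearizations at the fixed points have a nonconstant closed trajectory.

Two complements show where the conjecture breaks down. If $\omega(\pi_2(M))$ is discrete, let $r(M)$ be its positive generator, or $\infty$ if the group is zero.

**Proposition D.** *Suppose $\omega(\pi_2(M))$ is discrete. Let $H$ be quasi-autonomous with no nonconstant contractible closed trajectory. Suppose the global maximum and minimum points of $H_0$ are unique and nondegenerate. If $L(H)\le r(M)$, the path is homotopically minimal.*

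This is a variant of known arguments [O1, O3, Ke]. If $\omega$ vanishes on $\pi_2(N)$, then $r(S^2(a)\times N)=a$. So the lengths in Theorem C and the threshold in Proposition D are both optimal.

**Proposition E.** *Every Darboux ball of dimension at least $4$ supports quasi-autonomous Hamiltonians of arbitrarily small length that have no nonconstant closed trajectory and are not homotopically minimal.*

Thus some hypothesis on the extrema is needed even in $\mathbb R^4$.

## 2. Proofs of Theorem A and Corollary B

The gluing construction below comes from [LM], and its use with two mutually inverse fibrations comes from [M2]. McDuff [M4] observed that the coefficient of $[M]$ is multiplicative in quantum homology when $u(M)=\infty$. We use this multiplicativity up to order $u(M)$, after normalizing the Seidel elements so that all their exponents are positive.

### 2.1 Two quoted results

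Both results hold for arbitrary closed symplectic manifolds. In [M1] and [Lu] they are proved with the Gromov–Witten invariants of Liu and Tian.

Let $\Lambda$ be the field of series $\sum n_jq^{\lambda_j}$ with $n_j\in\mathbb Q$ and real exponents $\lambda_j\to+\infty$. The quantum product on $H_*(M;\Lambda)$ is defined by
$$(\xi*\xi')\cdot\xi''=\sum_B\mathrm{GW}_B(\xi,\xi',\xi'')\,q^{\omega(B)}.$$

Let $E\to S^2$ be the fibration with fibre $M$ whose clutching function is a Hamiltonian loop $f$. Let $\Omega$ be a symplectic form on $E$ that restricts to $\omega$ on the fibres and is compatible with the orientation of the base. Put $A=\operatorname{vol}E/\operatorname{vol}M$, so that $[\Omega]-A\,\mathrm{PD}[M]$ is the coupling class. For a section class $\sigma$, define $S_\sigma\in H_*(M;\mathbb Q)$ by
$$S_\sigma\cdot\xi=\mathrm{GW}^E_\sigma([M],[M],\xi).$$

**(I) The Seidel representation** ([Se, LMP]; for general $M$, [M1]). *The element*
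$$S(f)=\sum_\sigma S_\sigma\,q^{\Omega(\sigma)-A}$$
*depends only on the homotopy class of $f$. It equals $[M]$ if $f$ is contractible, and $S(f)*S(f^{-1})=[M]$.*

**(II) Lu's inequality** ([Lu, Definition 1.2 and Theorem 1.10], based on work of Hofer–Viterbo and Liu–Tian). *Let $(E,\Omega)$ be closed, connected and of dimension at least $4$. Suppose $\mathrm{GW}_\sigma(pt,\alpha,\beta)\ne0$ with $\sigma\ne0$. Let $Q_0\subset\operatorname{int}Q_1$ be compact domains with connected smooth boundaries, and let $\alpha$ be represented by a cycle in $E\setminus Q_1$. Let $G\ge0$ be slow, zero on $Q_0$, and maximal outside $\operatorname{int}Q_1$. Suppose $0$ and $\max G$ are isolated among its critical values. Then $\max G\le\Omega(\sigma)$.*

### 2.2 Two fibrations

We may assume that $H_t$ and $K_t$ have mean zero. Indeed, adding a function of $t$ changes $R^\pm_\nu$ by a symplectic shear.

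We may also assume that $H_t$ and $K_t$ vanish for $t$ near $0$ and $1$. To see this, choose a smooth $\rho$ equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$, with $\rho'>0$ in between. Then $\widehat H_t=\rho'(t)H_{\rho(t)}$ has the same length and homotopy class as $H$. The map
$$(x,s,\rho(t))\mapsto(x,\rho'(t)s,t),\qquad \tfrac13<t<\tfrac23,$$
embeds $R_\nu^\pm(H)$ symplectically in $R^\pm_{\nu\max\rho'}(\widehat H)$. Hence $c^\pm(\widehat H)\ge c^\pm(H)$.

Now regard $t$ as a point of $S^1=\mathbb R/\mathbb Z$, and fix $\nu>0$. Choose smooth functions $\alpha_H,\beta_H$ on $S^1$ with
$$\nu<\min H_t-\alpha_H(t)<2\nu,\qquad \nu<\beta_H(t)-\max H_t<2\nu .$$
Choose $\alpha_K,\beta_K$ in the same way.

The loop $f_t=\phi_H^t(\phi_K^t)^{-1}$ is generated by the mean-zero Hamiltonian $F_t=H_t-K_t\circ f_t^{-1}$. The map
$$\Theta(x,s,t)=\big(f_t(x),\ s+F_t(f_t(x)),\ t\big)$$
is a symplectomorphism of $M\times\mathbb R\times S^1$. It takes the graph of $K$ to the graph of $H$. Put
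$$W=\{\alpha_H\le s\le H\}\cup\Theta\{K\le s\le\beta_K\}=\{\alpha_H(t)\le s\le\beta_K(t)+F_t(x)\}.$$

Collapse the characteristic circles on the two boundary components of $W$. Near the lower one, the quotient is identified with $M\times(\text{disc})$ by the coordinate $\sqrt{(s-\alpha_H)/\pi}\,e^{2\pi it}$. Near the upper one, apply $\Theta^{-1}$ and use $\sqrt{(\beta_K-s)/\pi}\,e^{-2\pi it}$. We obtain a closed symplectic manifold $(E,\Omega)$.

Choose $y:W\to[0,1]$ with $\partial_sy>0$, equal to $s-\alpha_H$ near the lower boundary and to $1+s-\beta_K-F$ near the upper one. Then $(y,t)$ induces a fibration $E\to S^2$. Its fibres are graphs over $M$ at constant $t$, so $\Omega$ restricts to $\omega$ on them. The coordinates $x$ and $f_t^{-1}(x)$ trivialize it away from the upper and lower pole respectively. Its clutching loop is therefore $f$. Since $F_t$ has mean zero,
$$A=\int_0^1(\beta_K-\alpha_H)\,dt.$$

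Interchanging $H$ and $K$ gives a fibration $(E',\Omega')$ with clutching loop $f^{-1}$ and $A'=\int_0^1(\beta_H-\alpha_K)\,dt$. Thus
$$A+A'<L(H)+L(K)+8\nu.\tag{2}$$
By construction, $E$ contains $R_\nu^-(H)$, and $E'$ contains a symplectic copy of $R_\nu^+(H)$. Write $S'_{\sigma'}$ for the classes defined by $E'$.

**Lemma 1.** *If $S_\sigma\cdot pt\ne0$, then $\Omega(\sigma)\ge c^-(H)$. If $S'_{\sigma'}\cdot pt\ne0$, then $\Omega'(\sigma')\ge c^+(H)$.*

*Proof.* Take a nonzero $G$ as in the definition of $c(R_\nu^-(H))$, and extend it by zero to $E$. Its support lies over the disc $\{0<y<1,\ 0<t<1\}$. A Hamiltonian fibration over $S^2$ has a section [LMP], so $\pi_1(M)\to\pi_1(E)$ is injective. Hence $G$ is slow on $E$.

Choose regular values $m_1<m_2$ in $(0,\max G)$, close to the two endpoints. Choose a smooth $h$ with $h(m_1)=0$ and $0\le h'\le1$, such that $h'>0$ exactly on $(m_1,m_2)$ and $h(m_2)$ is close to $m_2-m_1$.

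The function $h(m_2)-h\circ G$ is slow, and its extreme values are isolated among its critical values. It vanishes on a ball $Q_0$. It is maximal on a tubular neighbourhood of the lower polar fibre, whose complement we take as $Q_1$. Applying (II) with $\alpha=\beta=[M]$ gives $h(m_2)\le\Omega(\sigma)$. In the limit, $\max G\le\Omega(\sigma)$. The proof for $E'$ is the same. ∎

### 2.3 Proof of Theorem A

Multiply $S(f)*S(f^{-1})=[M]$ by $q^{A+A'}$ and intersect with a point. This gives
$$q^{A+A'}=\sum_{\sigma,\sigma',B}\mathrm{GW}_B(S_\sigma,S'_{\sigma'},pt)\;q^{\Omega(\sigma)+\Omega'(\sigma')+\omega(B)}.$$
So some term with nonzero coefficient has
$$A+A'=\Omega(\sigma)+\Omega'(\sigma')+\omega(B).$$
For this term $S_\sigma\neq0$ and $S'_{\sigma'}\neq0$. The classes $\sigma$ and $\sigma'$ therefore carry nonzero Gromov–Witten invariants of $(E,\Omega)$ and $(E',\Omega')$, so they have positive area. There are two cases.

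- If $B\ne0$, then $\omega(B)\ge u(M)$ by definition. Hence $A+A'>u(M)$.
- If $B=0$, the coefficient is the classical intersection number $(S_\sigma\cdot pt)(S'_{\sigma'}\cdot pt)$. Both factors are nonzero, so Lemma 1 gives $A+A'\ge c^-(H)+c^+(H)$.

Combine this with (2) and let $\nu\to0$ to get the first assertion.

If the paths are homotopic, then $S(f)=S(f^{-1})=[M]$. Lemma 1 then gives $A\ge c^-(H)$ and $A'\ge c^+(H)$ directly. Finally, (1) follows from $(*)$ by taking the infimum over $K$. ∎

### 2.4 Proof of Corollary B

We verify $(*)$ as in [LM, Proposition 3.1]. Normalize $\min H=0$, so that $\max H=L=L(H)$.

There is an area-preserving embedding $j$ of a neighbourhood of the disc $\{\pi|z|^2\le L\}$ into $\{s>-\nu,\ 0<t<1\}$ with $s(j(z))<\pi|z|^2$. It is obtained by sending concentric circles to nested rounded rectangles.

Choose a smooth $\chi$ that vanishes on $(-\infty,0]$, is constant near $L$, and satisfies $0\le\chi'\le1$, with $\chi(L)$ close to $L$. Put
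$$G(x,z)=\chi\big(H(x)-\pi|z|^2\big).$$
Along each orbit of $G$, the factor $\chi'$ is a constant $\lambda\in[0,1]$. The point $x$ follows the flow of $H$ at speed $\lambda$, and $z$ makes $\lambda$ turns per unit time. A nonconstant orbit of period less than $1$ must therefore have $z=0$, and it gives a nonconstant orbit of $H$ of period less than $1$. So $G$ is slow.

The map $\mathrm{id}\times j$ carries the support of $G$ into $R_\nu^-(H)$. Hence $c^-(H)\ge L$. The symplectomorphism $(x,s,t)\mapsto(x,-s,1-t)$ identifies $R_\nu^+(H)$ with $R_\nu^-(-H)$, so $c^+(H)\ge L$ as well. ∎

## 3. Proof of Theorem C

This proof uses no holomorphic curves. Write $S^2=\mathbb C\cup\{\infty\}$, with the round form of area $a$, and put
$$M=S^2(a)\times N,\qquad \mu(z,w)=\frac a{1+|z|^2}.$$
The flow of $\mu$ rotates $S^2$ with period $1$. Away from the poles we use coordinates $(\mu,\theta,w)$ with $\theta\in\mathbb R/\mathbb Z$.

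Our path first makes almost a full rotation. It then sits at the time-one map of a small Morse function for which $P$ is a saddle. Next we raise the value at this saddle without creating critical points, which lengthens the path. We do so away from the maximum set of a conjugate of $\mu$, so the conjugate rotation reaches the same endpoint more cheaply.

### 3.1 A function and a submanifold

**Lemma 2.** *There are a smooth function $b$ on $S^2\times N$, Morse functions $g,g_\infty$ on $N$, and a null-homotopic smooth map $v:N\to S^2$, all independent of $a$, with these properties.*

1. *$b=g(w)$ for $|z|\le1$, and $b=g_\infty(w)$ for $|z|\ge4$.*
2. *$g$ has a unique global maximum point $w_+$, with $g(w_+)=1$. The function $g_\infty$ has a unique global minimum point $w_-$, with $g_\infty(w_-)<1$.*
3. *At no point with $z\ne0,\infty$ is $db$ a positive multiple of $d\mu$.*
4. *$b<1$ on the graph $\Gamma=\{(v(w),w):w\in N\}$.*

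*Proof.* Let $\Delta\subset\mathbb C$ be the closed unit disc. Using a chart and cutoff functions, choose:

- a smooth embedding $\iota:\Delta\to N$, and put $w_+=\iota(0)$;
- a smooth map $\Pi:N\to\mathbb C$ with $\Pi\circ\iota=\mathrm{id}$;
- a smooth family of diffeomorphisms $f_\zeta$ of $N$, for $\zeta\in\Delta$, with $f_0=\mathrm{id}$ and $f_\zeta(\iota(\zeta))=w_+$.

Let $g$ be a Morse function that attains its maximum $1$ only at $w_+$. Then
$$g(f_\zeta(w))<1\quad\text{unless }w=\iota(\zeta).\tag{3}$$
The compact set $Z=\{|\Pi|\le\frac12\}$ contains $w_+$ and misses $\iota(\partial\Delta)$. So the continuous function $m(w)=\max_{|\zeta|=1}g(f_\zeta(w))$ is less than $1$ on $Z$. Choose a Morse function $g_\infty$ with a unique global minimum point such that $g_\infty>m$ on $N$ and $g_\infty<1$ on $Z$.

Choose smooth functions $\rho,\lambda:[0,\infty)\to[0,1]$ as follows. The function $\rho$ is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. The function $\lambda$ is nonincreasing, equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Put $\zeta(z)=\rho(|z|)\,z/|z|$ and
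$$b(z,w)=\lambda(|z|)\,g\big(f_{\zeta(z)}(w)\big)+\big(1-\lambda(|z|)\big)\,g_\infty(w).$$
Properties 1 and 2 hold by construction.

For property 3, first let $0<|z|<3$. If $db$ is a multiple of $d\mu$, its $w$-component vanishes. Then $f_{\zeta(z)}(w)$ is a critical point of $g$, so $db=0$. For $3\le|z|<\infty$, the radial derivative of $b$ is
$$\lambda'(|z|)\,\big(g(f_{z/|z|}(w))-g_\infty(w)\big)\ge0,$$
whereas that of $\mu$ is negative. This proves property 3.

Choose a smooth $\kappa\ge0$ equal to $1$ near $0$ and to $0$ on $[\frac12,\infty)$. Define
$$v_0:\mathbb C\to S^2,\quad v_0(\zeta)=-\kappa(|\zeta|)/\bar\zeta,\qquad v=v_0\circ\Pi .$$
The map $v_0$ is smooth, with $v_0(0)=\infty$. The map $v$ is null-homotopic because it factors through $\mathbb C$.

For property 4, let $z=v(w)$. If $w\notin Z$, then $z=0$ and $b(z,w)=g(w)<1$. If $w\in Z$, then $g_\infty(w)<1$. By (3), it remains to exclude the case that $z$ is finite and $w=\iota(\zeta(z))$. In that case $z=v_0(\zeta(z))$. If $\zeta(z)=0$, this says $z=\infty$. Otherwise $z\ne0$, and $v_0(\zeta(z))$ is a nonpositive real multiple of $z$. Both are contradictions. ∎

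**Lemma 3.** *For small $a$ there is $\psi\in\mathrm{Ham}(M)$ with $\psi(\{0\}\times N)=\Gamma$.*

*Proof.* Let $\Gamma_s$ be the graphs of a smooth homotopy from the constant map $0$ to $v$. The form induced on $\Gamma_s\cong N$ is $\omega_N+O(a)$, uniformly in $s$. So for small $a$ every $\Gamma_s$ is symplectic.

Represent the normal velocity of this family by a section $V_s$ of the symplectic normal bundle of $\Gamma_s$. Then $\iota_{V_s}\omega$ vanishes on $T\Gamma_s$. Hence there is a smooth family of functions $k_s$ with $k_s=0$ and $dk_s=\iota_{V_s}\omega$ along $\Gamma_s$. Their Hamiltonian flow carries $\Gamma_0$ to $\Gamma_s$. ∎

Fix such an $a$. Put $P=(0,w_+)$, $p=(\infty,w_-)$ and
$$C=(\{0\}\times\operatorname{Crit}g)\cup(\{\infty\}\times\operatorname{Crit}g_\infty).$$

### 3.2 Paths of time-one maps

Let $\mathcal V$ be the space of smooth functions on $M$ whose differential vanishes on $C$. We use two subsets.

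- $\mathcal K\subset\mathcal V$ consists of the functions with a unique global maximum at $P$ and a unique global minimum at $p$, both nondegenerate. It is a convex cone.
- $\mathcal U\subset\mathcal V$ consists of the functions $G$ with $\operatorname{Fix}\phi_G^1=C$ and all fixed points nondegenerate. It is open in $\mathcal V$.

We will use the following standard fact.

**(F)** *If $F$ ranges over a compact family of Morse functions on a closed symplectic manifold, then for all small $\varepsilon>0$ the fixed points of $\phi^1_{\varepsilon F}$ are exactly the critical points of $F$, and they are nondegenerate.*

Indeed, a $C^1$-small vector field has no nonconstant orbit of period at most $1$ [Y]. At a critical point the linearization is $\exp(\varepsilon D)$ with $D$ invertible.

**Lemma 4.** *Let $G_t$, $0\le t\le1$, be a smooth path in $\mathcal V$ with $G_0=-\mu$. Suppose $\dot G_t\in\mathcal K$ for all $t$, and $G_t\in\mathcal U$ for $t>0$. Let $\Phi_t$ be the time-one map of the autonomous Hamiltonian $G_t$. Then $\Phi_t$ is generated by a Hamiltonian $H$ with properties 1 and 2 of Theorem C, and*
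$$L(H)=a+G_1(P)-G_1(p).$$
*Moreover, $\{\Phi_t\}$ is homotopic with fixed endpoints to the loop $\{\phi_\mu^s\}$ followed by $\{\phi_{G_1}^s\}$.*

*Proof.* We have $\Phi_0=\mathrm{id}$. By variation of constants, the path is generated by
$$H_t=\int_0^1\dot G_t\circ\phi_{G_t}^{-s}\,ds,$$
where $\phi^s_{G_t}$ is the flow of $G_t$ with $t$ held fixed. This flow fixes $C$ pointwise. So each integrand lies in $\mathcal K$, and hence $H_t\in\mathcal K$. Also $H_t=\dot G_t$ at $P$ and $p$. Integrating in $t$ gives the length, since $\mu(P)-\mu(p)=a$.

Property 2 is the hypothesis $G_t\in\mathcal U$. The last assertion follows from the square $(s,t)\mapsto\phi_{G_t}^s$, whose side $t=0$ is the inverse of the loop $\{\phi_\mu^s\}$. ∎

### 3.3 The path

Put $b_0=\lambda(|z|)g+(1-\lambda(|z|))g_\infty$. This function is rotation invariant and agrees with $b$ outside $\{1\le|z|\le4\}$. Choose $\delta>0$ with
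$$\delta\big(|\partial_\mu b_0|+2|\partial_\mu b|\big)<1\quad\text{everywhere}.\tag{4}$$

By Lemma 2, we can choose $b_*<1$ larger than both $b(p)$ and $\max_\Gamma b$. Let $\chi:\mathbb R\to[0,1]$ be smooth and nondecreasing, equal to $0$ on $(-\infty,b_*]$ and to $1$ on $[1,\infty)$. Then $\chi\circ b$ equals $1$ at $P$, and it vanishes at $p$ and near $\Gamma$.

Put $F_0=-\mu+3\delta b$, fix $T>2\operatorname{osc}F_0$, and put $F=F_0+T\,\chi\circ b$. For small $\varepsilon\in(0,\frac14)$, consider the polygonal path in $\mathcal V$ with vertices
$$G^{(0)}=-\mu,\quad G^{(1)}=\varepsilon(-3\mu+\delta b_0),\quad G^{(2)}=\varepsilon(-2\mu+2\delta b),\quad G^{(3)}=\varepsilon F.$$

**The edge directions lie in $\mathcal K$.** Let $f$ be one of $b_0$, $2b-b_0$ and $b$. By (4), $\mu+\delta f$ is strictly increasing in $\mu$. Near the two polar fibres it equals $\mu+\delta g$ and $\mu+\delta g_\infty$ respectively. So $\mu+\delta f\in\mathcal K$. Now
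$$\begin{aligned}
G^{(1)}-G^{(0)}&=\varepsilon(\mu+\delta b_0)+(1-4\varepsilon)\mu,\\
G^{(2)}-G^{(1)}&=\varepsilon\big(\mu+\delta(2b-b_0)\big),\\
G^{(3)}-G^{(2)}&=\varepsilon(\mu+\delta b)+\varepsilon T\,\chi\circ b .
\end{aligned}$$
The functions $\mu$ and $\chi\circ b$ lie in $\mathcal V$, are maximal at $P$, and are minimal at $p$. So all three differences lie in $\mathcal K$.

**For small $\varepsilon$, the polygon lies in $\mathcal U$ except at its initial point.**

*First edge.* Let $G=-\mu+t(G^{(1)}-G^{(0)})$ with $0<t\le1$. This function is rotation invariant, so its flow preserves $\mu$. Away from the poles, $\theta$ changes, up to a fixed sign, at the rate
$$\partial_\mu G=-1+t(1-3\varepsilon+\varepsilon\delta\,\partial_\mu b_0)\in(-1,0).$$
So $\phi_G^1$ has no fixed points there. Near each polar fibre, $\phi_G^1$ is the product of a nontrivial rotation with the time-one map of $t\varepsilon\delta g$ or $t\varepsilon\delta g_\infty$. Applying (F) on $N$ gives $G\in\mathcal U$.

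*Second edge.* Here
$$G/\varepsilon=-(3-s)\mu+\delta\big((1-s)b_0+2sb\big),\qquad 0\le s\le1.$$
By (4), its $\mu$-derivative is negative away from the poles. Near the polar fibres it is the sum of $-(3-s)\mu$ and a positive multiple of $g$ or $g_\infty$. So it is Morse with critical set $C$, and (F) applies.

*Third edge.* Here
$$G/\varepsilon=-(2-s)\mu+h_s\circ b,\qquad h_s(y)=(2+s)\delta y+sT\chi(y),\qquad 0\le s\le 1.$$
We have $h_s'>0$. At a critical point away from the poles, $db$ would be a positive multiple of $d\mu$, which Lemma 2 excludes. Near the polar fibres the function is the sum of $-(2-s)\mu$ and $h_s\circ g$ or $h_s\circ g_\infty$. So it is Morse with critical set $C$, and (F) applies again.

Parametrize the polygon by $[0,1]$, linearly on each edge. Round its two corners by convolution in $t$ with a narrow, even, nonnegative kernel. The derivative stays in $\mathcal K$ by convexity. The path stays in $\mathcal U$ for $t>0$ by openness.

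Lemma 4 now gives a Hamiltonian $H$ with properties 1 and 2, and
$$L(H)=a+\varepsilon\big(F(P)-F(p)\big)\ge a+\varepsilon(T-\operatorname{osc}F_0)>a+\varepsilon\operatorname{osc}F_0.\tag{5}$$
Property 3 follows for small $\varepsilon$.

### 3.4 A shorter homotopic path

Let $\mu'=\mu\circ\psi^{-1}$, with $\psi$ from Lemma 3. Its flow is the loop $\psi\phi_\mu^t\psi^{-1}$, which is homotopic to $\phi_\mu^t$ through based loops. By Lemma 4, the path
$$t\mapsto\phi_{\mu'}^t\circ\phi_{\varepsilon F}^t$$
is homotopic to $\{\phi_H^t\}$ with fixed endpoints. It is generated by $(\mu'+\varepsilon F)\circ\phi_{\mu'}^{-t}$, so its length is $\operatorname{osc}(\mu'+\varepsilon F)$.

The function $\mu'$ takes values in $[0,a]$ and equals $a$ exactly on $\Gamma$. Since $\chi\circ b$ vanishes near $\Gamma$, for small $\varepsilon$ we have
$$0\le\mu'+\varepsilon T\,\chi\circ b\le a .$$
Therefore $\operatorname{osc}(\mu'+\varepsilon F)\le a+\varepsilon\operatorname{osc}F_0$. By (5), this is strictly less than $L(H)$. ∎

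## 4. Proofs of the complements

### 4.1 Proof of Proposition D

We use the spectral invariant $\ell(H)$ of the fundamental class [O2, O3, U]. With the appropriate sign convention, it has the following properties when $\omega(\pi_2(M))$ is discrete.

- **(S1)** $\int_0^1\min(H_t-K_t)\,dt\le\ell(H)-\ell(K)\le\int_0^1\max(H_t-K_t)\,dt$.
- **(S2)** $\ell(H)$ is the action of a capped contractible one-periodic orbit. The actions of a constant orbit $x$ form the set $\int_0^1H_t(x)\,dt+\omega(\pi_2(M))$.
- **(S3)** For mean-zero $H$, the number $\ell(H)$ depends only on the homotopy class of the path.
- **(S4)** $\ell(f)=\max f$ for $C^2$-small autonomous $f$.

Let $P$ be the common maximum point, and normalize $H_t(P)=0$. Put $H_t^\tau=\tau H_{\tau t}$. By (S1) and (S4), $\ell(H^\tau)$ is continuous in $\tau$ and nonpositive.

Since $P$ is the unique maximum point of $H_0$ and is nondegenerate, there is $k>0$ with $H_t\ge kH_0$ for all $t$. So for some small $\tau_0>0$ we have $\ell(H^{\tau_0})\ge\ell(\tau_0kH_0)=0$.

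Let $\tau\ge\tau_0$. Every contractible one-periodic orbit of $H^\tau$ is a constant $x$, and $x$ is a critical point of $H_0$. The set $\operatorname{Crit}H_0\setminus\{P\}$ is compact, and $H_0<0$ on it. Hence there is $\eta\in(0,r(M))$, independent of $\tau$, such that for every such $x\ne P$,
$$-r(M)\le-L(H)\le\int_0^\tau H_t(x)\,dt\le\int_0^{\tau_0}H_t(x)\,dt\le-\eta .$$
By (S2), $\ell(H^\tau)$ never lies in $(-\eta,0)$. By continuity, $\ell(H)=0$. Undoing the normalization gives $\ell(H)=\int_0^1\max H_t\,dt$.

The inverse path is generated by $\bar H_t=-H_t\circ\phi_H^t$, which satisfies the same hypotheses. So $\ell(\bar H)=-\int_0^1\min H_t\,dt$. If $H$ and $K$ have mean zero and generate homotopic paths, then
$$L(H)=\ell(H)+\ell(\bar H)=\ell(K)+\ell(\bar K)\le L(K).\qquad∎$$

### 4.2 Proof of Proposition E

By rescaling, it suffices to give one compactly supported example in $\mathbb C^{n-1}\times\mathbb C$, $n\ge2$. Write points as $(w,z)$, and put $x=\pi|w|^2$ and $y=\pi|z|^2$. Up to sign, the flow of a function $h(x,y)$ rotates $w$ and $z$ by $\partial_xh$ and $\partial_yh$ turns per unit time. Any two such flows commute.

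**First stage.** Let $B$ be smooth and convex, zero on $[0,9]$ and positive beyond. Put
$$Q=(\tfrac12+x)y+B(x).$$
Choose $\eta>0$ so small that $\partial_xQ=y+B'(x)<1$ on the compact set $\{Q\le\eta\}$. Let $h=\chi(Q)$, where $-1\le\chi'\le0$, $\chi'=-1$ on $[0,\eta/2]$, and $\chi=0$ on $[\eta,\infty)$.

Consider a closed trajectory of $h$ on which $\chi'(Q)\ne0$. If $x>0$, it must have $\partial_xQ=0$, so $y=0$ and the trajectory is constant. If $x=0$, then $0<|\partial_yh|\le\frac12$, so again $y=0$ and the trajectory is constant. Thus all closed trajectories of $h$ are constant.

**Second stage.** Choose $\beta(x,y)$ with $0\le\beta\le1$ and $\beta(8,0)=1$, supported in $\{|x-8|\le\frac14,\ Q\le\eta/2\}$. Choose $\tau>0$ with $\tau|\nabla\beta|<\frac14$. Our path is the flow of $h$ for time $1$ followed by the flow of $\beta$ for time $\tau$, smoothly reparametrized. It is quasi-autonomous and has length $\chi(0)+\tau$.

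During the second stage the path passes through the time-one maps of $h+t\beta$, for $0<t\le\tau$. On $\operatorname{supp}\beta$ we have $\partial_y(h+t\beta)\in(-9,-8)$, so a fixed point there has $y=0$. At such a point $\partial_xh=0$, which forces $\partial_x\beta=0$. The point is therefore stationary throughout both stages. Outside $\operatorname{supp}\beta$ the second stage does nothing. So the path has no nonconstant closed trajectory.

**Shortening.** We use Sikorav's trick, as in [Sch]. The path is homotopic to the flow of $G=h+\tau\beta$, which has the same length. Write $G=G_1+G_2$, where both summands are nonnegative nondecreasing functions of $G$, with $G_1=0$ on $\{G\le\chi(0)\}$ and $\max G_1>\tau/2$. Their flows commute, and $\operatorname{osc}G=\operatorname{osc}G_1+\operatorname{osc}G_2$.

The support of $G_1$ lies in $\operatorname{supp}\beta\cap\{Q\le\tau\}$, where $y\le4\tau/33$. Displacing this disc in the $z$-plane, with a cutoff in $x$, displaces $\operatorname{supp}G_1$ by a compactly supported path $\psi$ of length less than $\tau/8$. Let $\phi$ be the path generated by $G_1/2$. In the universal cover,
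$$\phi^2=(\phi\cdot\psi\phi\psi^{-1})\,(\psi\cdot\phi^{-1}\psi^{-1}\phi).$$
The first factor is generated by $\frac12(G_1+G_1\circ\psi^{-1})$. The two summands have disjoint supports, so its length is $\frac12\max G_1$. The second factor has a representative of length less than $\tau/4<\frac12\max G_1$.

So the flow of $G_1$ can be strictly shortened in its homotopy class, and hence so can the flow of $G$. ∎
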